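\documentclass[10pt,a4paper,oneside,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\cc}{\mathbb C}
\newcommand{\rr}{\mathbb R}
\newcommand{\qq}{\mathbb Q}
\newcommand{\zz}{\mathbb Z}
\newcommand{\pp}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dft}{def}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Exp}{Exp}
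\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\begin{abstract}
We determine which real-valued homomorphisms on $K_0$ satisfy Atiyah's $L^2$-index theorem. For flat bundles of projective modules over a Banach algebra $A$, on any compact Hausdorff space, the theorem holds for every trace, continuous or not. Conversely, each class in $K_0(A)$ which is annihilated by all traces is the index of a flat bundle on the surface of genus two. For quasitraces on $C^*$-algebras the theorem fails, and we bound the error in terms of Gromov norms. The bound is attained on closed oriented surfaces and hyperbolic $3$-manifolds. This rests on a computation of the positive cone in $K_0$ of the full $C^*$-algebra of a surface group.
\end{abstract}

\title[The $L^2$-index theorem for traces and quasitraces]{The $L^2$-index theorem for arbitrary traces\\ and its failure for quasitraces}
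\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

An elliptic operator twisted by a flat bundle of projective $A$-modules has an index in $K_0(A)$. Atiyah's $L^2$-index theorem \cite{At} and its descendants say that a tracial state sees very little of this class: it returns the untwisted index multiplied by the dimension of the fiber. This is the reason why the canonical trace is integral on the image of the assembly map of a torsion-free group.

The theorem has been extended several times. L\"uck \cite{Lu} treats the center-valued trace, and Schick \cite{Sch} treats flat Hilbert module bundles on manifolds, with continuous traces. Antonini, Azzali and Skandalis cover continuous traces on $\ell^1$-algebras \cite{AAS1} and free and proper actions on $C^*$-algebras \cite{AAS2}, and they have recently brought lower semicontinuous traces into their framework \cite{AAS3}. Kaad and Proietti \cite[Theorem B and Section 4]{KP} prove the theorem for faithful tracial states over second-countable compact Hausdorff spaces, and they conjecture that second-countability is superfluous. All of these works use some continuity of the trace, as well as its additivity.

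In the first part of this paper we show that continuity is irrelevant and that additivity is exactly what is needed. The index theorem holds for every trace on every unital Banach algebra, over every compact Hausdorff space (Theorem \ref{t:A}). This contains the conjecture of \cite{KP}, although the passage to general spaces is the easy step. The difficulty is that Chern--Weil theory produces integrals of commutators, which a discontinuous trace has no reason to annihilate. We work in subalgebras on which such integrals are finite sums of commutators. We then prove that indices of flat bundles are subject to no further constraint (Theorem \ref{t:B}). Here we use the first Kashiwara--Vergne equation, following Robert \cite{Ro}, who applied it to commutator subgroups in $C^*$-algebras.

The second part concerns quasitraces, or equivalently, as far as indices go, states on $K_0$. Quasitraces on exact $C^*$-algebras are traces \cite{Ha}, but a counterexample to Kaplansky's general question has recently been found by OpenAI \cite{OAI}, see also \cite{BR2}. We prove that for quasitraces the index theorem is replaced by an inequality of Milnor--Wood type, and we find the optimal constant in degree two (Theorem \ref{t:D}). The main step is to decide which higher indices of a surface are represented by projections over the full group $C^*$-algebra (Theorem \ref{t:C}). This step does not use \cite{OAI}, so it gives another proof that quasitraces need not be traces. Like \cite{OAI}, and like the work of Villadsen \cite{Vi} before it, it tests comparison of projections on vector bundles. Our bundles live on Hecke correspondences \cite{NR}, and the obstruction is a variant of the Chern class used by Beauville \cite{Be} to represent the diagonal of a moduli space.

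We do not determine the optimal constants of Theorem \ref{t:D} in degrees four and higher, and we do not know whether they are nonzero.

\section{Preliminaries and main results}

Throughout, $A$ is a unital complex Banach algebra and $X$ is a compact Hausdorff space. Homomorphisms of Banach algebras are bounded but need not be unital, and $\hot$ is the projective tensor product.

Let $[A,A]$ be the set of finite sums of commutators and put $A_\natural=A/[A,A]$. \emph{No closure is taken.} By a \emph{trace} we mean an additive map $\tau$ from $A$ to an abelian group with $\tau(ab)=\tau(ba)$. The induced map $\tau_*$ on $K_0(A)$ factors through the Hattori--Stallings trace
\[
T\colon K_0(A)\to A_\natural,\qquad T[e]=\tr(e)+[A,A],
\]
where $\tr$ is the sum of the diagonal entries. Recall that $\tr$ induces an isomorphism $M_n(A)_\natural\cong A_\natural$.

Let $q\in M_m(A)$ be an idempotent. A \emph{flat $A$-bundle} $E$ over $X$ with fiber $P=qA^m$ is given by a finite open cover $\{V_i\}$ and locally constant maps
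\[
g_{ij}\colon V_i\cap V_j\to qM_m(A)q,\qquad g_{ii}=q,\quad g_{ij}g_{jk}=g_{ik}.
\]
We call $E$ \emph{unitary} if $A$ is a $C^*$-algebra and $g_{ij}^*=g_{ji}$. The sections of $E$ define a class $[E]\in K_0(C(X,A))$. If $X$ is a connected finite complex, we write $\cL$ for the Mi\v{s}\v{c}enko bundle, whose fiber is the \emph{full} group $C^*$-algebra $C^*(\pi_1X)$.

For metrizable $X$ we put $K_0(X)=KK_0(C(X),\cc)$. In general we follow Skandalis \cite{Sk} and let $K_0(X)$ be the inverse limit of the groups $K_0(X')$ over the metrizable quotients $X'$ of $X$. Kasparov's group maps to this limit. The following is standard, and we include the argument to fix the definition.

\begin{proposition}
There is a bilinear pairing
\[
\langle\,\cdot\,,\,\cdot\,\rangle\colon K_0(C(X,A))\times K_0(X)\to K_0(A),
\]
natural in $X$ and in $A$, which is the Kasparov product when $A$ is a $C^*$-algebra.
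\end{proposition}

\begin{proof}
Since $C(X,A)$ is the directed union of the algebras $C(X',A)$, we may assume that $X$ is metrizable. The functor $D\mapsto K_0(D\hot A)$ on separable $C^*$-algebras is homotopy invariant and split exact. It is stable, because $(D\otimes\mathcal K)\hot A$ is the closed union of the algebras $M_n(D)\hot A$. By Higson's theorem \cite{Hi}, such functors and the natural transformations between them factor through $KK$. So each $x\in K_0(X)$ gives a map $K_0(C(X)\hot A)\to K_0(A)$ with the stated properties.

It remains to identify $K_0(C(X)\hot A)$ with $K_0(C(X,A))$. By the density theorem \cite[Appendix A]{Bo} it suffices to show that a pointwise invertible $a\in C(X)\hot M_n(A)$ is invertible. If $a$ is not left invertible, it kills a nonzero vector in a simple module. By Schur's lemma $C(X)$ acts on this module through a point of $X$, and $a$ is not invertible at that point. Right inverses are treated in the same way.
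\end{proof}

Naturality in $A$ gives $\langle\xi\times z,x\rangle=\langle\xi,x\rangle z$ for $\xi\in K^0(X)$ and $z\in K_0(A)$. We put $\ind(x)=\langle[1],x\rangle\in\zz$, and we define the \emph{index} and the \emph{index defect} by
\[
\ind_E(x)=\langle[E],x\rangle,\qquad \dft_E(x)=\ind_E(x)-\ind(x)[P]\in K_0(A).
\]

\begin{theoremA}\label{t:A}
Let $A$ be a unital Banach algebra, let $X$ be a compact Hausdorff space, and let $E$ be a flat $A$-bundle over $X$ with fiber $P$. Then $T(\dft_E(x))=0$ for all $x\in K_0(X)$. Equivalently, every trace $\tau$ on $A$ satisfies
\[
\tau_*(\ind_E(x))=\ind(x)\cdot\tau_*[P].
\]
\end{theoremA}

Even for separable $C^*$-algebras of type I, this is a stronger constraint than the one given by all continuous traces (Proposition \ref{p:example}). The next theorem shows that it is the only constraint. For a closed connected oriented surface $\Sigma$, let $D_\Sigma\in K_0(\Sigma)$ be the class of the Dirac operator. It is characterized by $\langle[V],D_\Sigma\rangle=\deg V$ for vector bundles $V$, so $\ind(D_\Sigma)=0$. We write $\Sigma_g$ for the surface of genus $g$.

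\begin{theoremA}\label{t:B}
Let $A$ be a unital Banach algebra and let $z\in K_0(A)$ satisfy $T(z)=0$. Then $z=\dft_E(D_{\Sigma_2})$ for some flat $A$-bundle $E$ over $\Sigma_2$. If $A$ is a $C^*$-algebra, then $E$ can be chosen unitary.
\end{theoremA}

Since real-valued homomorphisms extend from subgroups of $A_\natural$, the two theorems give the following.

\begin{corollary}
The index defects of flat $A$-bundles are exactly the elements of $\ker T$. A homomorphism $K_0(A)\to\rr$ vanishes on all of them if and only if it is induced by a trace $A\to\rr$.
\end{corollary}

Now let $A$ be a unital $C^*$-algebra. A class in $K_0(A)$ is \emph{positive} if it is represented by a projection in a matrix algebra over $A$. A homomorphism $\delta\colon K_0(A)\to\rr$ is \emph{positive} if it is nonnegative on these classes, and it is a \emph{state} if moreover $\delta[1]=1$. By a \emph{quasitrace} we mean a normalized $2$-quasitrace. The states on $K_0(A)$ are precisely the maps induced by quasitraces \cite{BR1}.

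Let $\Gamma=\pi_1\Sigma_g$ with $g\geq2$ and put $y=\ind_\cL(D_{\Sigma_g})$. The group $K_0(C^*(\Gamma))$ is free abelian on $[1]$ and $y$, by \cite{HK}. Our third result describes its order.

\begin{theoremA}\label{t:C}
The class $n[1]+ky\in K_0(C^*(\Gamma))$ is positive if and only if
\[
n=k=0\qquad\text{or}\qquad n>(g-1)|k|.
\]
Consequently, the values of the quasitraces of $C^*(\Gamma)$ on $y$ fill the interval $[1-g,g-1]$.
\end{theoremA}

The index theorem predicts the value $0$. For general spaces the error is controlled by the Gromov seminorm $\|\cdot\|_1$ on real singular homology, that is, the infimum of $\sum|a_i|$ over the cycles $\sum a_i\sigma_i$ in a given class. We write $\ch_{2j}(x)\in H_{2j}(X;\qq)$ for the components of the homological Chern character.

\begin{theoremA}\label{t:D}
There are universal constants $C_j$, with $C_1=1/4$, such that
\[
\big|\delta(\ind_E(x))-\ind(x)\,\delta[P]\big|\leq\delta[P]\sum_{j\geq1}C_j\|\ch_{2j}(x)\|_1
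\]
for every connected finite complex $X$, every $x\in K_0(X)$, every unitary flat $A$-bundle $E$ over $X$ with fiber $P$, and every positive homomorphism $\delta\colon K_0(A)\to\rr$.

If $X$ is a closed oriented surface or a closed oriented hyperbolic $3$-manifold, then for every $x$ equality is attained by $E=\cL$ and some quasitrace on $C^*(\pi_1X)$.
\end{theoremA}

So the index theorem holds for all quasitraces whenever the Gromov norms vanish. In particular $y$ is not the defect of a unitary flat bundle on a sphere or a torus, and the genus in the unitary part of Theorem \ref{t:B} is minimal. On a closed oriented hyperbolic $3$-manifold the Gromov norm on $H_2$ is twice the Thurston norm \cite{Gab}, so the Thurston norm can be read off from the order on $K_0(C^*(\pi_1X))$.

\begin{corollary}
Let $M$ be an $AW^*$-factor of type $\mathrm{II}_1$, and identify $K_0(M)$ with $\rr$ by the dimension function. If $M$ is a $W^*$-algebra, then all index defects vanish. Otherwise every real number is the index defect of a unitary flat $M$-bundle over $\Sigma_2$.
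\end{corollary}

\begin{proof}
In the first case the dimension function comes from a trace. In the second case $M$ has no tracial state \cite[Section 1.3]{BR2}. Hence $M=[M,M]$ by Pop's theorem \cite{Po}, and Theorem \ref{t:B} applies to every class.
\end{proof}

\section{Chern characters for discontinuous traces}

In this section $Y$ is a finite simplicial complex. We construct a Chern character on $K_0(C(Y,A))$ with coefficients in $A_\natural$. The formula is the usual one of Connes and Karoubi \cite{Co,Ka}. What has to be found is a domain on which it is well behaved.

\subsection{Controlling commutators}
We give $A\hot A$ the bimodule structure $a(u\otimes v)b=au\otimes vb$ and consider the derivation
\[
\partial\colon A\to A\hot A,\qquad \partial a=a\otimes1-1\otimes a.
\]
For a finite set $S\subseteq A$, let $J_S$ and $W_S$ be the images of the bounded maps
\begin{align*}
j_S\colon(A\hot A)^S&\to A\hot A,&(u_s\otimes v_s)_s&\mapsto\textstyle\sum_su_s(\partial s)v_s,\\
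A^S&\to A,&(a_s)_s&\mapsto\textstyle\sum_s[a_s,s].
\end{align*}
We equip them with the \emph{quotient} norms. Then $J_S$ is a Banach $A$-bimodule, and $W_S$ is a Banach space which embeds continuously in $A$ and lies inside $[A,A]$. Put
\[
A_S=\{a\in A\mid\partial a\in J_S\},\qquad\|a\|_S=\|a\|+\|\partial a\|_{J_S}.
\]
This is a differential norm of the kind studied in \cite{BC}.

\begin{lemma}\label{l:AS}
The following hold.
\begin{enumerate}
\item $A_S$ is a unital Banach algebra containing $S$.
\item If $a\in M_n(A_S)$ is invertible in $M_n(A)$, then $a^{-1}\in M_n(A_S)$.
\item The commutator is a bounded bilinear map $A\times A_S\to W_S$.
\item A homomorphism $\varphi\colon A\to A'$ maps $A_S$ boundedly into $A'_{S'}$ whenever $S'\supseteq\varphi(S)\cup\{\varphi(1)\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The space $A_S$ is isometric to a closed subspace of $A\oplus J_S$. The Leibniz rule shows that it is an algebra and that its norm is submultiplicative.

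(2) Applying $\partial$ entrywise, we have $\partial(a^{-1})=-a^{-1}(\partial a)a^{-1}\in M_n(J_S)$.

(3) For $c\in A$ define $\gamma_c\colon A\hot A\to A$ by $\gamma_c(u\otimes v)=vcu$. Then $\|\gamma_c\|\leq\|c\|$, and
\[
\gamma_c(\partial a)=[c,a],\qquad\gamma_c(u(\partial s)v)=[vcu,s].
\]
So if $\partial a=j_S((\xi_s)_s)$, then $[c,a]=\sum_s[\gamma_c(\xi_s),s]$. This gives the bound.

(4) We have $(\varphi\otimes\varphi)(J_S)\subseteq J_{S'}$. With $e=\varphi(1)$ we also have
\[
\partial\varphi(a)=(\partial e)\varphi(a)+(\varphi\otimes\varphi)(\partial a)+\varphi(a)\partial e.
\]
Hence $\varphi(A_S)\subseteq A'_{S'}$, and the closed graph theorem gives boundedness.
\end{proof}

\subsection{Integration modulo commutators}
Let $\Omega^*(Y;A_S)$ be the differential graded algebra of families of smooth $A_S$-valued forms on the closed simplices of $Y$ which are compatible with restriction to faces. We form the directed union
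\[
\Omega^*=\bigcup_S\Omega^*(Y;A_S).
\]
The algebra $\Omega^0$ is dense in $C(Y,A)$, since it contains all $A$-valued polynomials in the barycentric coordinates. By Lemma \ref{l:AS}(2), the resolvent of an element of $M_n(\Omega^0(Y;A_S))$ takes values in $M_n(A_S)$. It is smooth in all variables, because inversion in a Banach algebra is smooth. Hence $M_n(\Omega^0)$ is closed under holomorphic functional calculus in $M_n(C(Y,A))$, and \cite[Chapter III, Appendix C]{Co} gives
\begin{equation}\label{eq:dense}
K_0(\Omega^0)\cong K_0(C(Y,A)).
\end{equation}

\begin{lemma}\label{l:closed}
Let $c$ be a simplicial $2k$-cycle of $Y$ with complex coefficients. The map $\Omega^{2k}\to A_\natural$ induced by $\omega\mapsto\int_c\omega$ vanishes on exact forms and on graded commutators.
\end{lemma}

\begin{proof}
The first assertion is Stokes' theorem. On a simplex, the graded commutator of two forms $\alpha,\beta\in\Omega^*(Y;A_S)$ is $\sum_{I,J}[\alpha_I,\beta_J]\,dt_I\wedge dt_J$. By Lemma \ref{l:AS}(3), its coefficients are continuous functions with values in the Banach space $W_S$. Their integrals therefore belong to $W_S\subseteq[A,A]$.
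\end{proof}

A closed graded trace $\int$ of degree $2k$ on any differential graded algebra $\Omega^*$ defines a homomorphism $[e]\mapsto\int\tr(e(de)^{2k})$ on $K_0(\Omega^0)$. This fact is purely algebraic \cite[Sections III.1 and III.3]{Co}, and it extends to vector-valued traces by composition with linear functionals. From \eqref{eq:dense} and Lemma \ref{l:closed} we obtain
\[
\Ch_c\colon K_0(C(Y,A))\to A_\natural,\qquad\Ch_c[e]=\int_c\tr\big(e(de)^{2k}\big)+[A,A],
\]
where $e$ is an idempotent over $\Omega^0$. By Lemma \ref{l:AS}(4), $\Ch_c$ is natural in $A$. For $A=\cc$ it is a nonzero constant, depending only on $k$, times the classical Chern character evaluated on $c$.

\subsection{A cohomological index formula}

\begin{lemma}\label{l:natural}
Let $\theta_A\colon K_0(C(Y,A))\to A_\natural$ be homomorphisms which are natural in $A$. If $\theta_\cc=0$, then $\theta_A=0$ for every $A$.
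\end{lemma}

\begin{proof}
The exterior product $K^*(Y)\otimes K_*(A)\otimes\qq\to K_*(C(Y,A))\otimes\qq$ is an isomorphism, since it is a map of cohomology theories which is bijective for a point. As $A_\natural$ is torsion-free, it suffices to consider products. The corner embedding $\iota\colon A\to M_n(A)$ induces an isomorphism $\iota_\natural$.

Let $\xi\in K^0(Y)$ and let $e\in M_n(A)$ be an idempotent. Define $\varphi\colon\cc\to M_n(A)$ by $\varphi(1)=e$. Then $\iota_\natural\theta_A(\xi\times[e])=\varphi_\natural\theta_\cc(\xi)=0$.

Let $\eta\in K^1(Y)$ and $u\in GL_n(A)$, and choose $R\geq\max\{1,\|u\|,\|u^{-1}\|\}$. Let $B$ be the commutative Banach algebra of Laurent series $\sum b_j\zeta^j$ with $\sum|b_j|R^{|j|}<\infty$, and define $\varphi\colon B\to M_n(A)$ by $\varphi(\zeta)=u$. Then
\[
\iota_\natural\theta_A(\eta\times[u])=\varphi_\natural\theta_B(\eta\times[\zeta]).
\]
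The characters of $B$ separate the points of $B_\natural=B$, so $\theta_\cc=0$ implies $\theta_B=0$.
\end{proof}

\begin{proposition}\label{p:formula}
For each $x\in K_0(Y)$ there are $2k$-cycles $c_k$, $k\geq0$, such that
\[
T\langle\xi,x\rangle=\sum_k\Ch_{c_k}(\xi)
\]
for every unital Banach algebra $A$ and every $\xi\in K_0(C(Y,A))$.
\end{proposition}

\begin{proof}
The classical Chern character identifies $K^0(Y)\otimes\cc$ with $H^{\mathrm{ev}}(Y;\cc)$. We can therefore choose the cycles so that the formula holds for $A=\cc$. Now apply Lemma \ref{l:natural} to the difference of the two sides.
\end{proof}

\section{Arbitrary traces --- Proof of Theorem A}

We first reduce to simplicial complexes.

\begin{lemma}\label{l:nerve}
Every flat $A$-bundle over $X$ is the pullback of a flat $A$-bundle over a finite simplicial complex which has constant transition functions with respect to the cover by open stars.
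\end{lemma}

\begin{proof}
Choose closed sets $K_i\subseteq V_i$ whose interiors cover $X$. Each point has an open neighborhood $U$ which lies in one of the $K_i$ and is such that every $g_{ij}$ is constant on $U\cap K_i\cap K_j$. Indeed, if the point is in $K_i\cap K_j$ we use local constancy, and otherwise we make this intersection empty.

Choose a finite subcover $\{U_a\}$ with $U_a\subseteq K_{i(a)}$. Then $g_{i(a)i(b)}$ takes a constant value $h_{ab}$ on each nonempty $U_a\cap U_b$. These constants satisfy the cocycle identity on every simplex of the nerve $Y$, so they define a flat bundle over $Y$. A partition of unity gives a map $X\to Y$ under which the preimage of the star of $a$ lies in $U_a$. The pullback along this map is the given bundle.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{t:A}}]
By Lemma \ref{l:nerve} and naturality, we may assume that $X=Y$ and that $E$ is given by constants $h_{ab}$. Let $t_a$ be the barycentric coordinates and put $\phi_a=t_a(\sum_bt_b^2)^{-1/2}$. The class $[E]$ is represented by the idempotent $e=(\phi_a\phi_bh_{ab})_{a,b}$, whose entries belong to $\Omega^0$.

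Fix a simplex and one of its vertices $o$. On this simplex we have $e=vw$, where $v$ is the column $(\phi_ah_{ao})_a$ and $w$ is the row $(\phi_bh_{ob})_b$. Since $\sum\phi_a^2=1$, we find
\[
wv=q,\qquad w\,dv=dw\,v=\sum_a\phi_a\,d\phi_a\,q=0,\qquad dw\,dv=\sum_ad\phi_a\wedge d\phi_a\,q=0.
\]
It follows that $e\,de=v\,dw$ and $e(de)^2=v\,dw\,(dv\,w+v\,dw)=0$.

Thus $\Ch_c$ vanishes on both $[E]$ and $1\times[P]$ when $c$ has positive dimension. It takes the same value on these two classes when $c$ has dimension zero, because $\tr(e)=\tr(q)$. Proposition \ref{p:formula} now gives $T(\ind_E(x))=T\langle1\times[P],x\rangle=\ind(x)\,T[P]$.
\end{proof}

\begin{remark}
Suppose that $G$ is generated by $S=\{s_1,\dots,s_r\}$, that $A$ is a Banach algebra completion of $\cc G$, and that $E=\tilde X\times_GA$ for a principal $G$-bundle $\tilde X\to X$. By Lemma \ref{l:AS} we have $\cc G\subseteq A_S$ and $[A_S,A_S]\subseteq W_S$. Applying Theorem \ref{t:A} to $A_S$, we can write $\ind_E(x)=[e]-[f]$ with
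\[
\tr(e)-\tr(f)=\ind(x)\,1+\sum_{j=1}^r[a_j,s_j],\qquad a_j\in A.
\]
So one commutator for each generator suffices.
\end{remark}

We finish the section by showing that discontinuous traces carry additional information. The use of an Euler class to count commutators goes back to \cite{PP}.

\begin{proposition}\label{p:example}
There are a separable unital $C^*$-algebra $A$ of type I and a class $z\in K_0(A)$ such that $T(z)\neq0$, while $\tau_*(z)=0$ for every continuous trace $\tau$.
\end{proposition}

\begin{proof}
Let $L$ be the tautological line bundle over $\cc\pp^{n^3}$, and let $B_n$ be the algebra of endomorphisms of the bundle $\cc^n\oplus L^{\oplus n}$. It contains $M_n\oplus M_n$, with matrix units $e^n_{ij}$ and $f^n_{ij}$, which we take to be zero if $\max\{i,j\}>n$. Let $A\subseteq\prod B_n$ be generated by $1$, by $\bigoplus B_n$, and by the sequences $e_{ij}=(e_{ij}^n)_n$ and $f_{ij}=(f_{ij}^n)_n$. The quotient $A/\bigoplus B_n$ is the unitization of $\mathcal K\oplus\mathcal K$, so $A$ is of type I. Put $z=[e_{11}]-[f_{11}]$.

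Finitely many sections $s_i$ of $L$ with $\sum|s_i|^2=1$ give $e_{11}^n-f_{11}^n=\sum[s_i^*,s_i]$. Modulo $[A,A]$ we may therefore discard the coordinates $n<m$ of $e_{11}-f_{11}$, and then replace the remaining ones by $\frac1m\sum_{j\leq m}(e_{jj}^n-f_{jj}^n)$. The result has norm $1/m$. Hence continuous traces vanish on $z$.

Suppose that $e_{11}-f_{11}=\sum_{j=1}^N[a_j,b_j]$, and look at the coordinate $n=2N$. The blocks $\cc^n\to L^{\oplus n}$ of the $2N$ elements $a_j,b_j$ form a section of $L^{\oplus n^3}$. Since $c_1(L)^{n^3}\neq0$, this section has a zero. At that point all $a_j$ and $b_j$ preserve $\cc^n$, and taking the trace on $\cc^n$ gives $1=0$.
\end{proof}

\section{Genus two --- Proof of Theorem B}

Let $B=M_n(A)$. We treat two cases at once. In the first, $\mathfrak h=B$ and $H$ is the identity component of the invertible group of $B$. In the second, $A$ is a $C^*$-algebra, $\mathfrak h$ consists of the skew-adjoint elements of $B$, and $H$ is the identity component of the unitary group.

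Let $\tilde H$ be the universal covering group, with exponential map $\Exp\colon\mathfrak h\to\tilde H$. Denote by $\Delta(a)$ the class of $\Exp(a)$ in the abelianization of the abstract group $\tilde H$. Clearly $\Delta(ma)=m\Delta(a)$ for $m\in\zz$, and $\Delta(vav^{-1})=\Delta(a)$ for $v\in H$.

The deformation in the next proof is due to Kashiwara and Vergne \cite{KV}. It was adapted to Banach algebras by Robert \cite{Ro}, following Rouvi\`ere. We reproduce it because we need the resulting identity in $\tilde H$.

\begin{lemma}\label{l:KV}
The map $\Delta$ is additive, and $\Delta([a,b])=0$ for all $a,b\in\mathfrak h$.
\end{lemma}

\begin{proof}
Sorting the terms of the Campbell--Hausdorff series by their outermost bracket, we can write $\log(e^be^a)-a-b$ as a bracket with $a$ plus a bracket with $b$. Since $(e^s-1)/s$ is invertible near $s=0$, we obtain
\begin{equation}\label{eq:KV}
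\log(e^be^a)=a+b+(e^{-\ad a}-1)\Phi(a,b)+(1-e^{\ad b})\Psi(a,b),
\end{equation}
where $\Phi$ and $\Psi$ are $\mathfrak h$-valued, analytic near the origin, and zero at the origin.

Let $a,b$ be small. We solve, for $t\in[0,1]$ and with values in $H$, the equations
\[
\dot v=\Phi_tv,\qquad\dot w=\Psi_tw,\qquad v(0)=w(0)=1,
\]
where $a_t=vav^{-1}$, $b_t=wbw^{-1}$, $\Phi_t=t^{-1}\Phi(ta_t,tb_t)$ and $\Psi_t=t^{-1}\Psi(ta_t,tb_t)$. The right-hand sides are smooth at $t=0$ and small, so the solution exists on the whole interval. Put $u=e^{ta_t}e^{tb_t}$. By \eqref{eq:KV},
\[
\dot uu^{-1}=e^{t\ad a_t}\big(a_t+b_t+(e^{-t\ad a_t}-1)\Phi_t+(1-e^{t\ad b_t})\Psi_t\big)=t^{-1}\log u.
\]
With $\ell=\log u$, the left-hand side equals $\frac{e^{\ad\ell}-1}{\ad\ell}\dot\ell$. The operator appearing here is invertible and fixes $\ell$, so $\dot\ell=\ell/t$. Hence $\ell(t)=t\dot\ell(0)=t(a+b)$. Lifting the path $u$ to $\tilde H$ gives
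\[
\Exp(a_1)\Exp(b_1)=\Exp(a+b).
\]
Thus $\Delta(a+b)=\Delta(a)+\Delta(b)$ for small $a,b$. The general case follows on dividing by a large integer.

For the second assertion, rescale $a$ and $b$ so that $a$ is small, and put $c=\frac{\ad a}{e^{\ad a}-1}b\in\mathfrak h$. Then $[a,b]=e^ace^{-a}-c$, which is annihilated by $\Delta$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{t:B}}]
Write $z=[p]-[p']$ with idempotents $p,p'\in B=M_n(A)$, chosen self-adjoint in the $C^*$-case. Since $T(z)=0$, we have $p-p'\in[B,B]$. It follows that $2\pi i(p-p')$ is a sum of brackets of elements of $\mathfrak h$. In the $C^*$-case this holds because the skew-adjoint part of $[a+ia',b+ib']$ is $[a,b]-[a',b']$ for $a,a',b,b'\in\mathfrak h$.

By Lemma \ref{l:KV}, the element
\[
\gamma=\Exp(2\pi ip)\Exp(2\pi ip')^{-1}\in\pi_1(H)\subseteq\tilde H
\]
is a product of $g$ group commutators in $\tilde H$, and we may take $g\geq2$. Projecting to $H$, we get a representation $\pi_1\Sigma_g\to H$, and hence a flat bundle $E'$ over $\Sigma_g$ with fiber $A^n$.

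We determine its class as in \cite{Mi}. The chosen lifts of the generators are paths in $H$ which trivialize $E'$ over the $1$-skeleton. On the boundary of the $2$-cell this trivialization differs from the flat one by the loop $\gamma$. So $E'$ is pulled back, along the map $\Sigma_g\to S^2$ collapsing the $1$-skeleton, from the bundle with clutching function $\gamma$. The loop $\gamma$ is the image of $z$ under the Bott map. For one of the two orientations of $\Sigma_g$ we therefore have
\[
[E']=1\times[A^n]+([L]-1)\times z,
\]
where $L$ is a line bundle of degree one.

Choose an orientation-preserving covering $\pi\colon\Sigma_g\to\Sigma_2$ with $g-1$ sheets. The direct image $E=\pi_*E'$ is flat, and it is unitary if $E'$ is. Moreover,
\[
[E]=(\pi_*1)\times[A^n]+\pi_*([L]-1)\times z.
\]
Direct images under unramified coverings preserve degrees, so $\dft_E(D_{\Sigma_2})=z$.
\end{proof}

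\section{The positive cone --- Proof of Theorem C}

Fix a complex structure, a K\"ahler metric and a base point $o$ on $\Sigma=\Sigma_g$, where $g\geq2$. Recall that a holomorphic vector bundle is \emph{stable} (\emph{semistable}) if every nonzero subsheaf of smaller rank has smaller (no greater) slope $\deg/\rk$. We use the following classical facts.
\begin{itemize}
\item Stable bundles exist in every rank and degree. Those of rank $k$ and degree one have a fine moduli space, which is a smooth projective variety of dimension $k^2(g-1)+1$ \cite[Chapter 5]{Ne}.
\item A stable bundle has a hermitian metric of constant central curvature. This is the Narasimhan--Seshadri theorem in the form of \cite{Do}.
\item Identify holomorphic structures on the hermitian bundle $\Sigma\times\cc^k$ with unitary connections. In the Sobolev topology, the limit of the Yang--Mills flow is a continuous retraction of the semistable structures onto the flat connections, and it commutes with unitary gauge transformations. This is due to Daskalopoulos \cite{Da} and R\aa de \cite{Rd}, see also \cite[Theorem 4.2]{Ra}.
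\end{itemize}

For a holomorphic bundle $F$ of rank $k$ and degree $d$, let $x_F\in K_0(\Sigma)$ be the class of the Dolbeault operator with coefficients in the dual bundle $F^*$. We have $K_0(\Sigma)=\Hom(K^0(\Sigma),\zz)$, so the Riemann--Roch theorem gives $x_F=kD_\Sigma-(d+k(g-1))[o]$. Hence
\begin{equation}\label{eq:RR}
-\ind_\cL(x_F)=\big(d+k(g-1)\big)[1]-ky.
\end{equation}
We will show that this class is positive for $d>0$ and is not positive for $d=0$.

\subsection{Constructing projections}

\begin{proposition}\label{p:positive}
If $d>0$, then the class \eqref{eq:RR} is positive.
\end{proposition}

\begin{proof}
We may take $F$ stable, with a metric of constant central curvature. Since $\cL$ is flat and unitary, the Bochner--Kodaira identity on sections of $F^*\otimes\cL$ reads
\[
2\,\bar\partial^*\bar\partial=\nabla^*\nabla+\frac{2\pi d}{k\operatorname{vol}(\Sigma)}.
\]
On the Hilbert $C^*(\Gamma)$-module of $L^2$-forms, the operator $\bar\partial+\bar\partial^*$ is regular and self-adjoint with compact resolvent, and its index is $\ind_\cL(x_F)$ \cite{MF,Sch}. By the identity above, $\bar\partial^*\bar\partial$ is invertible. So $0$ is at most an isolated point of the spectrum of $\bar\partial\bar\partial^*$, the module $\ker\bar\partial^*$ is finitely generated and projective, and the index is $-[\ker\bar\partial^*]$.
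\end{proof}

\subsection{A compact family of flat bundles}
From now on $F$ is a stable bundle of rank $k\geq1$ and degree zero, and we put $r=k^2(g-1)$.

\begin{lemma}\label{l:hecke}
There are a smooth projective variety $Y$ of dimension $r+k$ and a holomorphic bundle $\cE$ of rank $k$ over $\Sigma\times Y$ with the following properties.
\begin{enumerate}
\item Each $\cE_t=\cE|_{\Sigma\times\{t\}}$ is semistable of degree zero.
\item The set $Z=\{t\in Y\mid\cE_t\cong F\}$ is a nonempty subvariety of dimension at most $k-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cc_o$ be the skyscraper sheaf at $o$. Let $Y$ parametrize the pairs $t=(U,\lambda)$, where $U$ is stable of rank $k$ and degree one, and $\lambda\colon U\to\cc_o$ is a surjection taken up to scalars. This is a $\pp^{k-1}$-bundle over the fine moduli space, so $\dim Y=r+k$. The kernel $\cE$ of the universal surjection is a vector bundle with $\cE_t=\ker\lambda$, which has degree zero. A nonzero subsheaf of $\cE_t$ of rank less than $k$ is also a subsheaf of $U$. It therefore has slope less than $1/k$, and hence degree at most zero. This proves (1).

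Consider a nonsplit extension $0\to F\to U\to\cc_o\to0$. The sheaf $U$ is locally free, because a nonzero torsion subsheaf would split the sequence. If $U'\subseteq U$ is nonzero of rank less than $k$, then
\[
\deg U'\leq\deg(U'\cap F)+1\leq0
\]
by the stability of $F$. So $U$ is stable. The universal extension thus defines a morphism from $\pp\operatorname{Ext}^1(\cc_o,F)\cong\pp^{k-1}$ to $Y$, and its image is $Z$.
\end{proof}

We regard $[\cE]$ as an element of $K_0(C(\Sigma,C(Y)))$ and put
\[
\kappa=-\langle[\cE],x_F\rangle\in K^0(Y).
\]

\begin{lemma}\label{l:flatten}
If $-\ind_\cL(x_F)$ is positive, then $\kappa$ is the class of a topological vector bundle.
\end{lemma}

\begin{proof}
Choose a hermitian metric on $\cE$. For a small open ball $O\subseteq Y$, the bundle $\cE|_{\Sigma\times O}$ has a smooth unitary trivialization. In it, the $\cE_t$ form a continuous family of semistable holomorphic structures on $\Sigma\times\cc^k$. We apply the Daskalopoulos--R\aa de retraction. By gauge equivariance the result is independent of the trivialization, so we obtain a flat unitary connection on each $\cE_t$, depending continuously on $t\in Y$.

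Parallel transport gives a fiberwise unitary action of $\Gamma$ on $V=\cE|_{\{o\}\times Y}$, together with an isomorphism of topological bundles $\tilde\Sigma\times_\Gamma V\cong\cE$. The action extends to a $*$-homomorphism $C^*(\Gamma)\to C(Y,\End V)$. Followed by the Morita equivalence with $C(Y)$, it sends $[\cL]$ to $[\cE]$, and hence $-\ind_\cL(x_F)$ to $\kappa$. Both maps preserve positivity.
\end{proof}

\subsection{The Euler class obstruction}

\begin{proposition}\label{p:euler}
The class $\kappa$ is not the class of a topological vector bundle.
\end{proposition}

\begin{proof}
Choose an effective divisor $\Theta$ on $\Sigma$ of degree so large that $H^1(F^*\otimes\cE_t(\Theta))=0$ for all $t$. The restriction maps
\[
u_t\colon H^0\big(F^*\otimes\cE_t(\Theta)\big)\to H^0\big(F^*\otimes\cE_t(\Theta)|_\Theta\big)
\]
form a morphism $u\colon V_0\to V_1$ of holomorphic vector bundles over $Y$. This complex represents the derived direct image of $F^*\otimes\cE$. In particular $\ker u_t=\Hom(F,\cE_t)$, and the index theorem for families gives
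\[
\kappa=[V_1]-[V_0],\qquad\rk V_1-\rk V_0=r.
\]
A nonzero map from a stable bundle to a semistable bundle of the same rank and degree is an isomorphism, and $\End F=\cc$. So $\ker u_t$ is a line for $t\in Z$, and it is zero otherwise.

Let $\pp(V_0)\to Y$ be the bundle of lines in $V_0$. For a bundle $W$ over $Y$, write $W(1)$ for the bundle of maps from the tautological line to the pullback of $W$. Then $u$ defines a holomorphic section of $V_1(1)$, whose zero set maps bijectively onto $Z$. Each component of the zero set has dimension at least
\[
\dim\pp(V_0)-\rk V_1=(r+k)+(\rk V_0-1)-\rk V_1=k-1.
\]
By Lemma \ref{l:hecke}(2), the zero set is nonempty and has exactly this expected dimension. The top Chern class of $V_1(1)$ is therefore Poincar\'e dual to a nonzero effective algebraic cycle \cite[Proposition 14.1]{Fu}. Such a cycle has positive degree in any projective embedding. Hence $c_{\mathrm{top}}(V_1(1))\neq0$ in $H^*(\pp(V_0);\qq)$.

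Suppose that $\kappa=[W]$ for a topological vector bundle $W$, necessarily of rank $r$. Then $[V_1(1)]=[V_0(1)]+[W(1)]$, and the Whitney formula gives
\[
c_{\mathrm{top}}(V_1(1))=c_{\mathrm{top}}(V_0(1))\,c_{\mathrm{top}}(W(1)).
\]
The inclusion of the tautological line is a nowhere vanishing section of $V_0(1)$, so the right-hand side is zero. This is a contradiction.
\end{proof}

We shall also use the Goodearl--Handelman formula \cite{GH}. If $A$ is a unital $C^*$-algebra and $K_0(A)$ admits a state, then for $w\in K_0(A)$ we have
\begin{equation}\label{eq:GH}
\max_{\delta\text{ a state}}\delta(w)=\inf\{n/k\mid n\in\zz,\ k\geq1,\ n[1]-kw\text{ is positive}\}.
\end{equation}

\begin{proof}[{\bf Proof of Theorem \ref{t:C}}]
The case $k=0$ is settled by the trivial representation. An orientation-reversing homeomorphism of $\Sigma$ induces an automorphism of $C^*(\Gamma)$ which sends $y$ to $-y$. It therefore suffices to consider $n[1]-ky$ with $k\geq1$.

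If $n>k(g-1)$, this class is positive by Proposition \ref{p:positive}. If it were positive for some $n\leq k(g-1)$, then by adding copies of $[1]$ it would be positive for $n=k(g-1)$. In view of \eqref{eq:RR}, this contradicts Lemma \ref{l:flatten} and Proposition \ref{p:euler}.

By \eqref{eq:GH}, the extreme values of the states on $y$ are $\pm(g-1)$. The states form a convex set, and all of them come from quasitraces.
\end{proof}

\section{Gromov norms --- Proof of Theorem D}

In this section all spaces are connected finite complexes and all flat bundles are unitary. The Chern character identifies $K_0(X)\otimes\qq$ with $H_{\mathrm{ev}}(X;\qq)$. So for a flat $A$-bundle $E$ and a positive homomorphism $\delta$ there is a unique class $\ch^\delta(E)\in H^{\mathrm{ev}}(X;\rr)$ with
\[
\delta(\ind_E(x))=\langle\ch^\delta(E),\ch(x)\rangle\qquad\text{for all }x\in K_0(X).
\]
It is natural in $X$, and its component of degree zero is $\delta[P]$. For $z\in H_{2j}(X;\rr)$ with $j\geq1$, we define
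\[
\|z\|_K=\max\big\{|\langle\ch^\delta(\cL),z\rangle|\ \big|\ \delta\text{ a state on }K_0(C^*(\pi_1X))\big\}.
\]
The maximum exists because the state space is nonempty and compact, and $\|\cdot\|_K$ is a seminorm. Every $E$ is obtained from $\cL$ through its holonomy $C^*(\pi_1X)\to\End_A(P)$. The pullback of $\delta$ is positive with value $\delta[P]$ on the order unit $[1]$, so
\begin{equation}\label{eq:universal}
|\langle\ch^\delta(E),z\rangle|\leq\delta[P]\,\|z\|_K.
\end{equation}
It remains to compare $\|\cdot\|_K$ with $\|\cdot\|_1$. The next lemma lists properties whose analogues for $\|\cdot\|_1$ are well known \cite{Gr}.

\begin{lemma}\label{l:norm}
The following hold.
\begin{enumerate}
\item $\|f_*z\|_K\leq\|z\|_K$ for every continuous map $f$.
\item If $\pi\colon\hat X\to X$ is a covering with $r$ sheets and $\pi^!$ is the transfer, then $\|\pi^!z\|_K=r\|z\|_K$.
\item $\|[\Sigma_g]\|_K=\max\{g-1,0\}=\frac14\|[\Sigma_g]\|_1$.
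\end{enumerate}
\end{lemma}

\begin{proof}
(1) Apply \eqref{eq:universal} to $f^*\cL$.

(2) The direct image $\pi_*$ is the Kasparov product with the class of the bimodule $C(\hat X)$ in $KK(C(\hat X),C(X))$. Writing $\pi^!x$ for the product of this class with $x\in K_0(X)$, we get $\ind_{\pi_*E}(x)=\ind_E(\pi^!x)$. For ordinary vector bundles, pushing forward a connection shows that the Chern character intertwines $\pi_*$ with the cohomological transfer. Dually, $\ch(\pi^!x)=\pi^!\ch(x)$. Hence
\[
\langle\ch^\delta(E),\pi^!z\rangle=\langle\ch^\delta(\pi_*E),z\rangle.
\]
As $\pi_*E$ has fiber $P^{\oplus r}$, inequality \eqref{eq:universal} gives $\|\pi^!z\|_K\leq r\|z\|_K$. The reverse inequality follows from (1) and $\pi_*\pi^!z=rz$.

(3) For $g\geq2$ the first equality is Theorem \ref{t:C}. For $g\leq1$ it follows from (1), using a self-map of degree two. The second equality is in \cite{Gr}.
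\end{proof}

\begin{proposition}\label{p:upper}
There are constants $C_j$, with $C_1=1/4$, such that $\|z\|_K\leq C_j\|z\|_1$ for all $X$ and all $z\in H_{2j}(X;\qq)$.
\end{proposition}

\begin{proof}
In degree two, $\|z\|_1$ is the infimum of $\sum|a_i|\,\|[S_i]\|_1$ over all expressions $z=\sum a_i(f_i)_*[S_i]$ with closed connected oriented surfaces $S_i$ \cite{BG,CL}. So the case $j=1$ follows from parts (1) and (3) of Lemma \ref{l:norm}.

In degree $n=2j$ we use a theorem of Gaifullin \cite{Gai}. It provides a closed connected oriented $n$-manifold $M$ and a constant $c_n$ with the following property. For every integral class $z\in H_n(X)$ and every $\varepsilon>0$, there are an $r$-sheeted covering $\hat M\to M$, a map $f\colon\hat M\to X$ and an integer $m\geq1$ such that
\[
f_*[\hat M]=mz\qquad\text{and}\qquad r/m\leq c_n\|z\|_1+\varepsilon.
\]
Applying Lemma \ref{l:norm} to the components of $\hat M$ gives $m\|z\|_K\leq r\|[M]\|_K$. We may thus take $C_j=c_n\|[M]\|_K$.
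\end{proof}

\begin{lemma}\label{l:fiber}
Let $N$ be a closed oriented $3$-manifold which fibers over the circle, with fiber $i\colon\Sigma_g\to N$ of genus $g\geq2$. Then $z=i_*[\Sigma_g]$ satisfies $\|z\|_K=\frac14\|z\|_1$.
\end{lemma}

\begin{proof}
We have $\|z\|_K\leq\frac14\|z\|_1\leq g-1$. By \eqref{eq:GH} it suffices to show that $n\geq k(g-1)$ whenever $k\geq1$ and $n[1]-k\,i_*y$ is positive.

Put $A=C^*(\Gamma)$, so that $C^*(\pi_1N)=A\rtimes_\alpha\zz$. The monodromy preserves the orientation, and hence $\alpha_*y=y$. Write $n[1]-ky=m[1]-[e]$ with a projection $e$ over $A$. Then $\alpha_*[e]=[e]$. After adding an identity matrix to $e$ and enlarging $m$ accordingly, positivity gives a matrix $v$ over $A\rtimes_\alpha\zz$, with $m$ rows, such that $v^*v=e$. Approximate $v$ by a matrix $w=we$ which satisfies $w^*w\geq e/2$ and whose entries have Fourier support in some interval $[-R,R]$.

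We use the regular representation on the Hilbert module $\ell^2(\zz,A)$, in which $e$ acts as $\bigoplus_j\alpha^{-j}(e)$. Restricted to the coordinates $1,\dots,l$, the operator $w$ takes values in the coordinates $1-R,\dots,l+R$. It is thus a finite matrix $w_l$ over $A$ with $(l+2R)m$ rows, and $w_l^*w_l\geq\frac12\bigoplus_{j=1}^l\alpha^{-j}(e)$. It follows that
\[
(l+2R)m[1]-l[e]
\]
is positive in $K_0(A)$. Apply a state $\delta$ with $\delta(y)=g-1$, which exists by Theorem \ref{t:C}, and let $l\to\infty$. We get $\delta[e]\leq m$, that is, $n\geq k(g-1)$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{t:D}}]
The inequality follows from \eqref{eq:universal} and Proposition \ref{p:upper}. Since every state comes from a quasitrace, the assertion about equality amounts to $\|z\|_K=\frac14\|z\|_1$ for $z\in H_2(X;\qq)$. For surfaces this is Lemma \ref{l:norm}(3).

Let $X$ be a closed oriented hyperbolic $3$-manifold and let $z\neq0$. We use Agol's virtual fibering theorem \cite{Ag1,Ag2}, see also \cite{FK}, in its Poincar\'e dual form: there is a finite covering $\pi\colon\hat X\to X$ such that $\pi^!z$ is a limit of rational multiples of fiber classes of fibrations $\hat X\to S^1$. The fibers can be taken connected, and they have genus at least two because $\hat X$ is hyperbolic. Seminorms on $H_2(\hat X;\rr)$ are continuous, so Lemma \ref{l:fiber} gives
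\[
\|\pi^!z\|_K=\tfrac14\|\pi^!z\|_1.
\]
The transfer multiplies both seminorms by the number of sheets, and the theorem follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ag1} I.~Agol, \emph{Criteria for virtual fibering}, J. Topol. \textbf{1} (2008).

\bibitem{Ag2} I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves and J.~Manning, Doc. Math. \textbf{18} (2013).

\bibitem{AAS1} P.~Antonini, S.~Azzali and G.~Skandalis, \emph{Flat bundles, von Neumann algebras and $K$-theory with $\rr/\zz$-coefficients}, J. K-Theory \textbf{13} (2014).

\bibitem{AAS2} P.~Antonini, S.~Azzali and G.~Skandalis, \emph{Bivariant $K$-theory with $\rr/\zz$-coefficients and rho classes of unitary representations}, J. Funct. Anal. \textbf{270} (2016).

\bibitem{AAS3} P.~Antonini, S.~Azzali and G.~Skandalis, \emph{Unbounded traces, Connes' index theorem for measured foliations, and the Godbillon--Vey invariant in $KK$-theory}, arXiv:2611.24679.

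\bibitem{At} M.~F. Atiyah, \emph{Elliptic operators, discrete groups and von Neumann algebras}, Ast\'erisque \textbf{32--33} (1976).

\bibitem{BG} J.~Barge and \'E.~Ghys, \emph{Surfaces et cohomologie born\'ee}, Invent. Math. \textbf{92} (1988).

\bibitem{Be} A.~Beauville, \emph{Sur la cohomologie de certains espaces de modules de fibr\'es vectoriels}, Geometry and analysis (Bombay, 1992), Tata Institute, 1995.

\bibitem{BC} B.~Blackadar and J.~Cuntz, \emph{Differential Banach algebra norms and smooth subalgebras of $C^*$-algebras}, J. Operator Theory \textbf{26} (1991).

\bibitem{BR1} B.~Blackadar and M.~R\o rdam, \emph{Extending states on preordered semigroups and the existence of quasitraces on $C^*$-algebras}, J. Algebra \textbf{152} (1992).

\bibitem{BR2} B.~Blackadar and M.~R\o rdam, \emph{On the OpenAI resolution of the quasitrace problem for $C^*$-algebras}, arXiv:2612.08292.

\bibitem{Bo} J.-B. Bost, \emph{Principe d'Oka, $K$-th\'eorie et syst\`emes dynamiques non commutatifs}, Invent. Math. \textbf{101} (1990).

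\bibitem{Co} A.~Connes, \emph{Noncommutative geometry}, Academic Press, 1994.

\bibitem{CL} D.~Crowley and C.~L\"oh, \emph{Functorial seminorms on singular homology and (in)flexible manifolds}, Algebr. Geom. Topol. \textbf{15} (2015).

\bibitem{Da} G.~D. Daskalopoulos, \emph{The topology of the space of stable bundles on a compact Riemann surface}, J. Differential Geom. \textbf{36} (1992).

\bibitem{Do} S.~K. Donaldson, \emph{A new proof of a theorem of Narasimhan and Seshadri}, J. Differential Geom. \textbf{18} (1983).

\bibitem{FK} S.~Friedl and T.~Kitayama, \emph{The virtual fibering theorem for $3$-manifolds}, Enseign. Math. \textbf{60} (2014).

\bibitem{Fu} W.~Fulton, \emph{Intersection theory}, second ed., Springer, 1998.

\bibitem{Gab} D.~Gabai, \emph{Foliations and the topology of $3$-manifolds}, J. Differential Geom. \textbf{18} (1983).

\bibitem{Gai} A.~A. Gaifullin, \emph{Combinatorial realisation of cycles and small covers}, European Congress of Mathematics (Krak\'ow, 2012), arXiv:1204.0208.

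\bibitem{GH} K.~R. Goodearl and D.~Handelman, \emph{Rank functions and $K_0$ of regular rings}, J. Pure Appl. Algebra \textbf{7} (1976).

\bibitem{Gr} M.~Gromov, \emph{Volume and bounded cohomology}, Publ. Math. IH\'ES \textbf{56} (1982).

\bibitem{Ha} U.~Haagerup, \emph{Quasitraces on exact $C^*$-algebras are traces}, C. R. Math. Acad. Sci. Soc. R. Can. \textbf{36} (2014).

\bibitem{Hi} N.~Higson, \emph{A characterization of $KK$-theory}, Pacific J. Math. \textbf{126} (1987).

\bibitem{HK} N.~Higson and G.~Kasparov, \emph{$E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space}, Invent. Math. \textbf{144} (2001).

\bibitem{KP} J.~Kaad and V.~Proietti, \emph{Index theory on the Mi\v{s}\v{c}enko bundle}, arXiv:1807.05757.

\bibitem{Ka} M.~Karoubi, \emph{Homologie cyclique et $K$-th\'eorie}, Ast\'erisque \textbf{149} (1987).

\bibitem{KV} M.~Kashiwara and M.~Vergne, \emph{The Campbell--Hausdorff formula and invariant hyperfunctions}, Invent. Math. \textbf{47} (1978).

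\bibitem{Lu} W.~L\"uck, \emph{The relation between the Baum--Connes conjecture and the trace conjecture}, Invent. Math. \textbf{149} (2002).

\bibitem{Mi} J.~Milnor, \emph{On the existence of a connection with curvature zero}, Comment. Math. Helv. \textbf{32} (1958).

\bibitem{MF} A.~S. Mi\v{s}\v{c}enko and A.~T. Fomenko, \emph{The index of elliptic operators over $C^*$-algebras}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{43} (1979).

\bibitem{NR} M.~S. Narasimhan and S.~Ramanan, \emph{Geometry of Hecke cycles I}, C.~P. Ramanujam: a tribute, Springer, 1978.

\bibitem{Ne} P.~E. Newstead, \emph{Introduction to moduli problems and orbit spaces}, Tata Institute, 1978.

\bibitem{OAI} OpenAI, \emph{A counterexample to Kaplansky's quasitrace conjecture and failure of tensor-product stable finiteness}, preprint, September 2026, github.com/openai/math.

\bibitem{PP} G.~K. Pedersen and N.~H. Petersen, \emph{Ideals in a $C^*$-algebra}, Math. Scand. \textbf{27} (1970).

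\bibitem{Po} C.~Pop, \emph{Finite sums of commutators}, Proc. Amer. Math. Soc. \textbf{130} (2002).

\bibitem{Rd} J.~R\aa de, \emph{On the Yang--Mills heat equation in two and three dimensions}, J. Reine Angew. Math. \textbf{431} (1992).

\bibitem{Ra} D.~A. Ramras, \emph{Yang--Mills theory over surfaces and the Atiyah--Segal theorem}, Algebr. Geom. Topol. \textbf{8} (2008), arXiv:0710.0681.

\bibitem{Ro} L.~Robert, \emph{Normal subgroups of invertibles and of unitaries in a $C^*$-algebra}, arXiv:1603.01884.

\bibitem{Sch} T.~Schick, \emph{$L^2$-index theorems, $KK$-theory, and connections}, New York J. Math. \textbf{11} (2005).

\bibitem{Sk} G.~Skandalis, \emph{On the group of extensions relative to a semifinite factor}, J. Operator Theory \textbf{13} (1985).

\bibitem{Vi} J.~Villadsen, \emph{Simple $C^*$-algebras with perforation}, J. Funct. Anal. \textbf{154} (1998).

\end{thebibliography}

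\end{document}
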